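\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Dom}{\mathbf{D}}
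\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Complete integrability and soliton resolution for the quantum Benjamin--Ono equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}\quad We study the quantum Benjamin--Ono equation on the line, for every $\hbar>0$ and around every classical datum in $L^2$. We prove that states resolve, as $t\to\pm\infty$, into countably many solitons, with no radiation. There are exactly two species. They travel in opposite directions and carry the charges $\pi(1\pm\sqrt{1+4\hbar})$, and we compute their local correlation functions. The soliton velocities are commuting conserved observables. If the datum decays and its integral avoids an explicit countable set, they form a complete system, and the flow becomes multiplication by a phase on a space of soliton configurations. The proof rests on an operator version of G\'erard's explicit formula and on a quantized form of Wu's identity.\\

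\noindent\textbf{Keywords}\quad quantum Benjamin--Ono equation, soliton resolution, Lax pair, shift semigroup, fractional charge, multi-solitons\\

\noindent\textbf{Each section opens with its statements, and the proofs follow.}

\tableofcontents

\section{Introduction}
We consider the Benjamin--Ono (BO) equation
\begin{equation}\label{BO}
\partial_t u=\partial_x(|\mathrm{D}|u-u^2),\qquad (t,x)\in\R\times\R,\qquad \mathrm{D}=-i\partial_x .
\end{equation}
A real-valued $u$ is determined by its positive-frequency part $\Pi u(x)=\int_0^\infty e^{ix\xi}b(\xi)\dd\xi$, and \eqref{BO} is equivalent to
\begin{equation}\label{BOb}
\partial_t b(\xi)=i\xi\Big(\xi b(\xi)-\int_0^\xi b(\eta)b(\xi-\eta)\dd\eta-2\int_0^\infty b(\eta)^*b(\xi+\eta)\dd\eta\Big),\qquad \xi>0.
\end{equation}
The \emph{quantum} BO equation is \eqref{BOb} for operators that satisfy, for a fixed $\hbar>0$,
\begin{equation}\label{CCR}
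[b(\xi),b(\eta)]=0,\qquad [b(\xi),b(\eta)^*]=\hbar\,\xi\,\delta(\xi-\eta).
\end{equation}

\noindent Sun \cite{Sun} constructed action--angle coordinates for \eqref{BO} on the manifold $\mathcal U_N$ of $N$-solitons, which consists of the functions with $\Pi u=\sum_{j=1}^N i/(x-z_j)$ and $\mathrm{Im}\,z_j<0$. General solutions of \eqref{BO} are now known to split into solitons and radiation \cite{GGM,DIS}. The quantum equation is an interacting field theory that does not conserve the number of bosons. It was proposed as a model for the edge of a fractional quantum Hall fluid, together with the prediction that a wave packet breaks into solitons of fractionally quantized charge \cite{BAW,Wie}. We prove soliton resolution and complete integrability for this equation. The resolution is stronger than in the classical case, because the radiation term disappears.

\begin{defi}
Let $\cF$ be the symmetric Fock space over $L^2(\R_+)$, with vacuum $\Omega$ and annihilation operators $a(\xi)$. The quantum field around $u_0\in L^2(\R,\R)$ is
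\begin{equation*}
b(\xi)=v(\xi)+\sqrt{\hbar\xi}\,a(\xi),\qquad v=\frac{\hat u_0}{2\pi}\Big|_{\R_+}.
\end{equation*}
\end{defi}

\noindent Thus $\Omega$ is the coherent state with mean $u_0$, and $u_0=0$ gives the vacuum representation. Other choices are needed for data with nonzero integral, such as solitons. Let $V:\cF\to L^2(\R_+;\cF)$ be the closed operator $(V\Psi)(\xi)=b(\xi)\Psi$. The momentum is $M=V^*V$. The Lax operator $\mathrm D-T_u$ becomes the operator on $L^2(\R_+;\cF)$ given by
\begin{equation}\label{Ldef}
(L\Phi)(\xi)=\xi\Phi(\xi)-\int_0^\xi b(\eta)\Phi(\xi-\eta)\dd\eta-\int_0^\infty b(\eta)^*\Phi(\xi+\eta)\dd\eta .
\end{equation}
For a locally bounded Borel function $\phi$ on $\R$ and $n\in\N=\{0,1,\dots\}$, we set
\begin{equation*}
\sigma(\phi)=V^*\phi(L)V,\qquad E_n=V^*L^nV,\qquad H=\hbar^{-1}E_1 .
\end{equation*}
Section \ref{sLax} shows that these operators commute with $M$ and are bounded on each space $\cF_R=\one_{[0,R]}(M)\cF$. In particular $H$ is essentially self-adjoint on $\bigcup_R\cF_R$. The field $e^{-itH}b(\xi)e^{itH}$ solves \eqref{BOb}, so the state at time $t$ is $\Psi_t=e^{itH}\Psi$.\\

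\noindent Let $q_-<0<q_+$ be the roots of
\begin{equation}\label{qeq}
q^2-q=\hbar .
\end{equation}
For $\lambda\neq0$ we define
\begin{equation*}
q(\lambda)=\begin{cases}q_+,&\lambda<0,\\ q_-,&\lambda>0,\end{cases}\qquad m(\lambda)=-q(\lambda)\lambda>0 .
\end{equation*}
The number $\lambda$ will label a soliton with velocity $-2\lambda$, charge $2\pi q(\lambda)$ and momentum $m(\lambda)$. Let $\X$ be the set of all subsets $\Lambda\subset\R\setminus\{0\}$ with $\sum_{\lambda\in\Lambda}|\lambda|<\infty$, equipped with the $\sigma$-algebra generated by the counting functions. Our first result gives the action variables.

\begin{mainthm}\label{thm1}
Let $\hbar>0$ and $u_0\in L^2(\R,\R)$.

\noindent$(\mathrm a)$. There is a projection-valued measure $\sP$ on $\X$, acting on $\cF$, such that for every $\phi$ and on every $\cF_R$,
\begin{equation}\label{spec}
\sigma(\phi)=\int_{\X}\sum_{\lambda\in\Lambda}m(\lambda)\phi(\lambda)\,\sP(\mathrm d\Lambda).
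\end{equation}
$(\mathrm b)$. Assume that $xu_0\in L^2$, and set $Q=\frac1{2\pi}\int_\R u_0$. Then $\sP$-almost every finite $\Lambda$ satisfies $\sum_{\lambda\in\Lambda}q(\lambda)=Q$, and $\sP$ has multiplicity one on the set of infinite $\Lambda$.

\noindent$(\mathrm c)$. Assume in addition that $Q\notin q_+\N+q_-\N$, or that $Q=0$ and $q_+/q_-$ is irrational. Then there are a measure $\mu$ on $\X$ and a unitary map $\cF\to L^2(\X,\mu)$ that turns each $E_n$ into multiplication by $\sum_{\lambda\in\Lambda}m(\lambda)\lambda^n$.
\end{mainthm}

\noindent For $\Psi\in\cF$ we write $\E_\Psi$ for integration against $\langle\sP(\mathrm d\Lambda)\Psi,\Psi\rangle$. We observe the field near a point $x$ through the operators
\begin{equation*}
B_g(x)=\int_{\R_+^r}g(\xi_1,\dots,\xi_r)\,e^{ix(\xi_1+\dots+\xi_r)}\,b(\xi_1)\cdots b(\xi_r)\dd\xi_1\cdots\mathrm d\xi_r,
\end{equation*}
where $r\geq1$ and $g\in C_c([0,\infty)^r)$. Let $\tilde g(\xi)$ be the integral of $g$ over $\{\xi_1+\dots+\xi_r=\xi\}$ with respect to $\mathrm d\xi_2\cdots\mathrm d\xi_r$, so that $\tilde g=g$ if $r=1$.

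\begin{defi}\label{defS}
Let $g$ and $g'$ have $r$ and $r'$ variables. The correlation function of the quantum soliton with label $\lambda\ne0$ is
\begin{equation*}
\sS_\lambda(g,g')=q(\lambda)^{r+r'}\int_0^{p}\tilde g(\xi)\overline{\tilde g'(\xi)}\Big(1-\frac\xi p\Big)^{\theta-1}\mathrm d\xi,\qquad p=\frac{m(\lambda)}\hbar,\quad\theta=\frac{q(\lambda)^2}\hbar .
\end{equation*}
\end{defi}

\begin{mainthm}[Soliton resolution]\label{thm2}
Let $\hbar>0$, $u_0\in L^2(\R,\R)$ and $\Psi\in\bigcap_s\Dom(M^s)$. The following limits hold as $t\to+\infty$ and as $t\to-\infty$.

\noindent$(\mathrm a)$. If $\rho(t)=o(|t|)$, then
\begin{equation}\label{riccati}
\iint_{|x-y|\le\rho(t)}\Big\|\Big(\Pi u(x)\,\Pi u(y)+i\,q\big(-\tfrac x{2t}\big)\frac{\Pi u(x)-\Pi u(y)}{x-y}\Big)\Psi_t\Big\|^2\mathrm dx\dd y\longrightarrow0 .
\end{equation}
$(\mathrm b)$. Let $n\ge1$, and let $\phi_1,\dots,\phi_n$ be bounded continuous functions with pairwise disjoint supports. For all test functions $g_a,g_a'$ as above,
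\begin{equation}\label{resolution}
\int_{\R^n}\prod_{a=1}^n\phi_a\big(-\tfrac{x_a}{2t}\big)\Big\langle\prod_{a=1}^nB_{g_a}(x_a)\Psi_t,\prod_{a=1}^nB_{g'_a}(x_a)\Psi_t\Big\rangle\frac{\mathrm dx}{(2\pi)^n}\longrightarrow\E_\Psi\prod_{a=1}^n\sum_{\lambda\in\Lambda}\phi_a(\lambda)\,\sS_\lambda(g_a,g_a').
\end{equation}
\end{mainthm}

\begin{rem}
For a classical field, the expression in \eqref{riccati} vanishes when $\Pi u=iq/(x-z)$. This is $q$ times a one-soliton, and it has integral $2\pi q$. Thus $(\mathrm a)$ says, in norm, that the field is locally a single soliton of one of the two species. Part $(\mathrm b)$ identifies the solitons and shows that they are uncorrelated once $\Lambda$ is given. They carry all the momentum: by \eqref{spec} and proposition \ref{pVel}, for every $\Psi\in\Dom(M^{1/2})$ and every bounded continuous $\phi$,
\begin{equation*}
\frac1{2\pi}\int_\R\phi\big(-\tfrac x{2t}\big)\|\Pi u(x)\Psi_t\|^2\dd x\longrightarrow\E_\Psi\sum_{\lambda\in\Lambda}m(\lambda)\phi(\lambda).
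\end{equation*}
This formula applies to $\Psi=\Omega$ for every $u_0\in L^2$.
\end{rem}

\begin{rem}
Let $\hbar\to0$ in definition \ref{defS}. If $\lambda<0$, then $\sS_\lambda(g,g')$ tends to $\int_0^\infty\tilde g\,\overline{\tilde g'}\,e^{-\xi/|\lambda|}\dd\xi$. This is the value of $\frac1{2\pi}\int B_g\overline{B_{g'}}\dd x$ on the classical soliton of velocity $-2\lambda$. If $\lambda>0$ and $r=r'=1$, then $\hbar^{-1}\sS_\lambda(g,g')\to\lambda g(\lambda)\overline{g'(\lambda)}$. So the second species degenerates into the quanta of the linear wave of frequency $\lambda$, and it takes the place of the radiation.
\end{rem}

\begin{rem}
Theorem \ref{thm2} gives no rate of convergence, and it describes local observables rather than the vector $\Psi_t$ itself. When $Q\in q_+\N+q_-\N$, we do not determine the multiplicity of $\sP$ on the nonempty finite configurations.
\end{rem}

\noindent By theorem \ref{thm1}, a decaying datum produces infinitely many solitons almost surely unless $Q\in q_+\N+q_-\N$. The manifolds of \cite{Sun}, multiplied by either charge, give data that produce finitely many.

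\begin{prop}\label{pUN}
Let $q\in\{q_+,q_-\}$ and $u_0\in q\,\mathcal U_N$. In the state $\Omega$, the set $\Lambda$ almost surely has exactly $N$ elements, and $q(\lambda)=q$ for each of them.
\end{prop}

\subsection{Notation}
Inner products are linear in the first argument, $\hat u(\xi)=\int e^{-ix\xi}u(x)\dd x$, and $\Dom(A)$ is the domain of $A$. We put $\cK^r=L^2(\R_+^r;\cF)$ and $\cK^0=\cF$, and we embed $\cK^r$ in $L^2(\R^r;\cF)$ by extension by zero. An operator on $\cF$ acts on these spaces pointwise. In particular $V:\cK^r\to\cK^{r+1}$ appends a last variable, and $V^*$ removes it. We write $D_a$ for multiplication by $\xi_a$ and $x_a=i\partial_{\xi_a}$ for the position operator on $L^2(\R^r;\cF)$. The index is dropped when $r=1$.\\

\noindent For $\eta\ge0$, the shift $S_\eta$ is the isometry of $\cK^1$ whose adjoint is $(S_\eta^*\Phi)(\xi)=\Phi(\xi+\eta)$. The operator $S^*_{\eta,a}$ acts in the same way on the variable $\xi_a$. On $\cK^2$ we denote by $\tau$ the exchange of the two variables. We define $\Delta:\cK^1\to\cK^2$ by
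\begin{equation*}
(\Delta\Phi)(\xi,\eta)=\Phi(\xi+\eta),\qquad\text{so that}\qquad(\Delta^*F)(\xi)=\int_0^\xi F(\xi-\eta,\eta)\dd\eta,\qquad\Delta^*\Delta=D .
\end{equation*}
For $a=1,2$ and $\kappa\geq0$ we have
\begin{equation}\label{DeltaS}
S^*_{\kappa,a}\Delta=\Delta S_\kappa^*,\qquad\|(e^{-i\kappa x_a}-S^*_{\kappa,a})\Delta\Phi\|\le\sqrt\kappa\,\|\Phi\| .
\end{equation}

\noindent The total momentum on $\cK^r$ is $\cM=M+\hbar(D_1+\dots+D_r)$, and $\cK^r_R=\one_{[0,R]}(\cM)\cK^r$. Unless stated otherwise, $R$ is fixed, $\Psi\in\cF_R$, and all operators are restricted to the spaces $\cK^r_R$. We abbreviate $\cK=\cK^1_R$. For operators, $O(\cdot)$ refers to the operator norm, with constants that may depend on $R$ and $\hbar$.\\

\noindent Finally, $e_k(\lambda)=e^{ik\lambda}$ and $\phi_t=\phi(-x/2t)$. In limits involving time, we take $t\to+\infty$, $k\geq0$ fixed and $\kappa=k/2t$. For $t\to-\infty$ one takes $k\le0$, and nothing else changes.

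\subsection{Organization of this paper}
Section \ref{sLax} constructs the dynamics. It lifts $H$ to an operator $\cH$ on $\cK$ that commutes with $L$.\\

\noindent In section \ref{sShift} we study the generator $G$ of the shift semigroup. It evolves into $G-2tL$, so $-2L$ is the asymptotic velocity. The operators $\sigma(\phi)$ are therefore long-time limits of the momentum density. From this we deduce that they commute, and we compute the commutators of their lifts with $G$.\\

\noindent Section \ref{sSpec} proves theorem \ref{thm1}. Commutativity allows us to regard $\sigma$ as a random measure on $\R$. A virial argument then gives
\begin{equation}\label{Wu}
\sigma\{\lambda\}^2+\lambda\,\sigma\{\lambda\}=\hbar\lambda^2\qquad\text{for $\sigma$-almost every }\lambda .
\end{equation}
For $\hbar=0$ this equation has two roots. The root $\sigma\{\lambda\}=-\lambda$ is Wu's identity for a soliton, and the root $\sigma\{\lambda\}=0$ is radiation. For $\hbar>0$ and $\lambda\neq0$, zero is no longer a root, and $\sigma$ is purely atomic. Multiplicity one comes from a dimension count.\\

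\noindent Section \ref{sRes} proves theorem \ref{thm2}. Equation \eqref{qeq} gives the factorization
\begin{equation}\label{square}
\cM+qL=(V-q\Delta)^*(V-q\Delta),\qquad q=q_\pm .
\end{equation}
Near a soliton, the local version of the left side equals $m(\lambda)+q(\lambda)\lambda=0$. Hence $V-q\Delta$ annihilates the state locally, and this determines the correlation functions. Proposition \ref{pUN} is proved in section \ref{sUN}.

\subsection{Related work}
For the classical equation, Wu \cite{Wu} found the identity that governs the eigenvalues of the Lax operator. It was extended to rough potentials in \cite{BKV}. G\'erard--Kappeler \cite{GK} constructed Birkhoff coordinates on the torus. Sun \cite{Sun} combined Wu's identity with the shift semigroup to integrate the flow on $\mathcal U_N$, and our formula for $[G,L]$ is the operator version of the one used there. G\'erard \cite{Ger} obtained an explicit formula for general solutions, which Killip--Laurens--Vi\c{s}an \cite{KLV} extended to the hierarchy. Using it, Gassot--G\'erard--Miller \cite{GGM} proved soliton resolution for decaying data. Solutions with infinitely many solitons are treated in \cite{GG}. The preprint \cite{DIS} gives an inverse scattering transform and a modified soliton resolution for all real $L^2$ data. The proof of corollary \ref{cExpl} follows the idea of \cite{Ger}.\\

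\noindent The quantum equation was related to the Calogero model by Abanov--Wiegmann \cite{AW}. On the torus, Nazarov--Sklyanin \cite{NS} introduced the operator-valued Lax matrix of which \eqref{Ldef} is the continuous version. They proved that the operators $E_n$ commute and are diagonalized by the Jack symmetric functions. Mickler--Moll \cite{MM} determined the spectrum of this matrix, and Moll \cite{Moll} obtained exact Bohr--Sommerfeld conditions. Our two species correspond to the long rows and the long columns of a Young diagram, as in the Thoma simplex \cite{KOO}. On the torus the spectrum is pure point and nothing scatters. On the line, the closest statements that we know of are the physical predictions of Bettelheim--Abanov--Wiegmann \cite{BAW} and Wiegmann \cite{Wie}, to which theorem \ref{thm2} gives a rigorous form. Our proofs use neither the periodic problem nor Jack functions.\\

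\noindent Describing particles by limits such as \eqref{resolution} is an idea of Araki--Haag \cite{AH}. Buchholz--Porrmann--Stein \cite{BPS} adapted it to particles that are accompanied by infinitely many soft bosons. The weight in definition \ref{defS} is the size-biased marginal of the Poisson--Dirichlet law with parameter $\theta$, and \eqref{square} is related to the reversibility of that law under splitting and merging \cite{MZZ}. For free fermions, the counterpart of proposition \ref{pUN} is the minimal excitation property of Lorentzian pulses \cite{KKL}.

\section{The Lax operator}\label{sLax}
We first write \eqref{CCR} as a pair of identities between bounded operators.

\begin{prop}\label{pV}
The closed operators $V$, $\Delta$ and their adjoints intertwine the spectral projections of $\cM$. They restrict to bounded operators between the spaces $\cK^r_R$, and
\begin{equation}\label{VV}
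\tau VV=VV\quad\text{on }\cF_R,\qquad VV^*=V^*\tau V+\hbar D\quad\text{on }\cK .
\end{equation}
\end{prop}

\begin{defi}
On $\cK$ we set $T=\Delta^*V$ and
\begin{equation*}
L=D-T-T^*,\qquad P=D^2-2TD-2DT^*,\qquad\cH=H+P,\qquad U_t=e^{it\cH}.
\end{equation*}
On $\cF_R$ we set $N_\kappa=V^*S_\kappa^*V=\int_0^\infty b(\eta)^*b(\eta+\kappa)\dd\eta$ for $\kappa\ge0$.
\end{defi}

\noindent The operators $L$, $H$ and $\cH$ are bounded and self-adjoint, and they commute with $\cM$. The definitions for different $R$ are compatible. This $L$ agrees with \eqref{Ldef}, since
\begin{equation}\label{Tform}
T\Phi=\int_0^\infty S_\eta V(\Phi(\eta))\dd\eta,\qquad(T^*\Phi)(\xi)=V^*S_\xi^*\Phi .
\end{equation}
Let $T_1$ and $L_1$ denote $T$ and $L$ acting on the first variable and on $\cF$. Then \eqref{VV} gives
\begin{equation}\label{VT}
VT=T_1V,\qquad VT^*=T_1^*V+\hbar D_2\Delta .
\end{equation}

\begin{prop}\label{pLax}
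We have
\begin{equation}\label{Heis}
VH-HV=D(D-T-2T^*)V,
\end{equation}
which is equation \eqref{BOb} for $e^{-itH}b(\xi)e^{itH}$. Moreover $\cH V=VH$ and $[\cH,L]=0$. In particular $V\Psi_t=U_tV\Psi$.
\end{prop}

\subsection{The commutation relations}
\begin{proof}[Proof of proposition \ref{pV}]
The claims about $\Delta$ are immediate. If $v=0$, then $M=\hbar\,\mathrm d\Gamma(\xi)$, and
\begin{equation}\label{intertw}
Ve^{isM}=e^{is(M+\hbar D)}V,\qquad s\in\R .
\end{equation}
In general, let $V_n$ and $M_n$ correspond to $v_n=v\one_{\xi>1/n}$. Both $v_n$ and $v_n/\sqrt\xi$ lie in $L^2$, so a Weyl operator conjugates $V_n$ to the case $v=0$. Hence $V_n$ satisfies \eqref{intertw}. Since $\|V_n-V\|=\|v_n-v\|_{L^2}\to0$, the self-adjoint operators $\left(\begin{smallmatrix}0&V_n^*\\V_n&0\end{smallmatrix}\right)$ converge in the norm resolvent sense. Thus $e^{isM_n}\to e^{isM}$ strongly, and \eqref{intertw} passes to the limit because $V$ is closed. The partial isometry in the polar decomposition of $V$ therefore intertwines $M$ and $\cM$. This proves the first two assertions, with $\|V\|\le\sqrt R$.\\

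\noindent Let $\mathcal C$ be the space of finite-particle vectors with compactly supported wave functions. Creation operators commute on $\mathcal C$. Testing $VV\Psi$ against $g\otimes g'\otimes\Psi'$, with $\Psi'\in\mathcal C$ and $g,g'\in L^2$ compactly supported, gives the first identity in \eqref{VV}. For $\Phi,\Phi'$ in the span of the vectors $g\otimes\Psi'$, \eqref{CCR} reads
\begin{equation*}
\langle V^*\Phi,V^*\Phi'\rangle=\langle\tau V\Phi,V\Phi'\rangle+\hbar\langle D\Phi,\Phi'\rangle .
\end{equation*}
This span is a form core for $\cM$, because the form norm of $\cM$ is equivalent to the one for $v=0$. The right side is continuous in that norm and $V^*$ is closed. So the identity extends to the form domain, which contains $\cK$.
\end{proof}

\subsection{The Lax pair}
\begin{proof}[Proof of proposition \ref{pLax}]
By \eqref{VV} and \eqref{VT},
\begin{equation*}
\hbar VH=VV^*LV=V^*\tau(L_1V-\hbar D_2\Delta)V+\hbar DLV .
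\end{equation*}
The symmetry of $VV\Psi$ gives $V^*\tau L_1VV=\hbar HV$. Also $V^*\tau D_2\Delta=DT^*$. This proves \eqref{Heis}. The same symmetry gives $DTV=2TDV$, so the right side of \eqref{Heis} is $PV$.\\

\noindent We say that $\Phi\mapsto\int_0^\xi c(\zeta)\Phi(\xi-\zeta)\dd\zeta$ has symbol $c$. Taking the commutator with $D$ multiplies the symbol by $\zeta$. The operators $T$ and $T^2$ have symbols $b$ and $b*b$. By the first identity in \eqref{VV}, $T$ commutes with $[D,T]$, so $2T[D,T]=[D,T^2]$. Let $T_N$ be the operator with symbol $N_\zeta$. Inserting the first formula of \eqref{Tform} in $\langle T\Phi,T\Phi'\rangle$ gives $T^*T=T_N+T_N^*$.\\

\noindent Applying $\Delta^*$ to \eqref{Heis}, we get $[T,H]=[D,[D,T]-T^2-2T_N]$. Therefore
\begin{equation*}
[H,L]=[T,H]-[T,H]^*=\big[D,\,[D,T-T^*]-T^2-2T^*T-T^{*2}\big].
\end{equation*}
In $[P,L]$, the terms that are linear in $T$ and $T^*$ add up to $-[D,[D,T-T^*]]$. In the quadratic terms the two products $TDT^*$ cancel, which leaves
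\begin{equation*}
2[TD+DT^*,T+T^*]=2T[D,T]+2[D,T^*T]+2[D,T^*]T^*=[D,T^2+2T^*T+T^{*2}].
\end{equation*}
Hence $[H+P,L]=0$.
\end{proof}

\section{The shift semigroup and the hierarchy}\label{sShift}
The operators $S_\kappa^*$ form a contraction semigroup on $\cK$. We write $S_\kappa^*=e^{-i\kappa G}$, so that $G=i\partial_\xi$ on $\Dom(G)=\cK\cap H^1(\R_+;\cF)$. For $\Phi\in\Dom(G)$ let $I_+\Phi=\Phi(0)$. We call a bounded operator on $\cK$ \emph{regular} if it preserves $\Dom(G)$. It is then bounded on $\Dom(G)$, by the closed graph theorem. Identities involving $G$ or $I_+$ are understood on $\Dom(G)$.

\begin{lem}\label{lG}
For every $\Phi\in\cK$,
\begin{equation}\label{bdry}
\lim_{\kappa\to0^+}\frac1\kappa\int_0^\kappa(L\Phi)(\xi)\dd\xi=-V^*\Phi .
\end{equation}
The operators $L$ and $\cH$ are regular, and
\begin{equation}\label{GL}
[G,L]=i-iVI_+,\qquad[G,L]L=i(L+VV^*),\qquad[G,\cH]=2iL,\qquad I_+\cH=HI_+ .
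\end{equation}
\end{lem}

\begin{cor}\label{cExpl}
We have $U_t^*GU_t=G-2tL$. Consequently, on $\cF_R$ and for $\mathrm{Im}\,z>0$,
\begin{equation*}
e^{-itH}\,\Pi u(z)\,e^{itH}=-i\,I_+(G-2tL-z)^{-1}V .
\end{equation*}
\end{cor}

\begin{prop}\label{pVel}
With $\kappa=k/2t$, we have $U_t^*S_\kappa^*U_t\to e^{ikL}$ strongly. Let $\Phi\in\cK$, and let $\phi$ be a bounded Borel function that is continuous almost everywhere for the spectral measure of $L$ at $\Phi$. Then, in norm and for $a=1,2$,
\begin{equation}\label{vel}
\phi_tU_t\Phi-U_t\phi(L)\Phi\to0,\qquad\phi_t(x_a)\Delta U_t\Phi-\Delta U_t\phi(L)\Phi\to0 .
\end{equation}
\end{prop}

\noindent We lift $N_\kappa$ to $\cK^r_R$, and $\sigma(\phi)$ to $\cK$ for $\phi\in C^1$, by setting
\begin{equation*}
\cN_\kappa=N_\kappa+\hbar\sum_{a=1}^rD_aS^*_{\kappa,a},\qquad\tilde\sigma(\phi)=\sigma(\phi)+\hbar\int_0^\infty S_\eta\,(\lambda\phi)'(L)\,S_\eta^*\dd\eta .
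\end{equation*}
The integrand vanishes on $\cK$ for $\hbar\eta>R$. The operators $\tilde E_n=\tilde\sigma(\lambda^n)$ are self-adjoint.

\begin{prop}\label{pHier}
Let $\phi$ be a polynomial or one of the functions $e_k$. Then $\tilde\sigma(\phi)$ is regular, and
\begin{equation}\label{hier}
[\tilde\sigma(\phi),L]=0,\qquad\tilde\sigma(\phi)V=V\sigma(\phi),\qquad[G,\tilde\sigma(\phi)]=i\hbar\,(\lambda\phi)'(L).
\end{equation}
The operators $E_n$ commute with one another, and so do the operators $\tilde E_n$. Furthermore $\cN_\kappa V=V\cN_\kappa$, and with $\kappa=k/2t$,
\begin{equation}\label{Nlim}
e^{-itH}N_\kappa e^{itH}\to\sigma(e_k)\ \text{ strongly},\qquad U_t^*\cN_\kappa U_t\to\tilde\sigma(e_k)\ \text{ weakly}.
\end{equation}
\end{prop}

\subsection{The explicit formula}
\begin{proof}[Proof of lemma \ref{lG}]
By \eqref{Tform}, $T^*\Phi$ is continuous in $\xi$ and equals $V^*\Phi$ at $0$. The mean of $D\Phi$ over $(0,\kappa)$ tends to $0$. By the Cauchy--Schwarz inequality, the mean of $T\Phi$ has norm at most $\|\one_{\xi_1+\xi_2<\kappa}V\Phi\|$, which also tends to $0$. This proves \eqref{bdry}.\\

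\noindent The operators $H$ and $T^*$ commute with $S_\kappa^*$, and $[G,D]=i$. By \eqref{Tform},
\begin{equation*}
[S_\kappa^*,T]\Phi=\int_0^\kappa S^*_{\kappa-\eta}V(\Phi(\eta))\dd\eta .
\end{equation*}
Dividing by $\kappa$ and letting $\kappa\to0$, we see that $T$ is regular with $[G,T]=iVI_+$. The first paragraph shows that $I_+D=I_+T=0$ and $I_+L=-V^*$. The four identities in \eqref{GL} follow.
\end{proof}

\begin{proof}[Proof of corollary \ref{cExpl}]
On $\Dom(G)$ we have $\frac{\mathrm d}{\mathrm dt}U_t^*GU_t=iU_t^*[G,\cH]U_t=-2L$. For the second claim, apply the identity $\int_0^\infty e^{iz\xi}\Phi(\xi)\dd\xi=-iI_+(G-z)^{-1}\Phi$ to $\Phi=U_tV\Psi$, and use $I_+U_t=e^{itH}I_+$.
\end{proof}

\subsection{The asymptotic velocity}
\begin{proof}[Proof of proposition \ref{pVel}]
By corollary \ref{cExpl}, $k\mapsto U_t^*S^*_{k/2t}U_t$ is the contraction semigroup generated by $iL-\frac i{2t}G$. These generators converge to the bounded operator $iL$ on the dense set $\Dom(G)$. The Trotter--Kato theorem gives the first claim.\\

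\noindent It follows that
\begin{equation*}
\langle e^{-i\kappa x}U_t\Phi,U_te^{ikL}\Phi\rangle=\langle S_\kappa^*U_t\Phi,U_te^{ikL}\Phi\rangle\to\|\Phi\|^2 .
\end{equation*}
This is the first limit in \eqref{vel} for $\phi=e_k$. The second limit for $\phi=e_k$ follows from \eqref{DeltaS}. Replacing $\Phi$ by $e^{-ikL}\Phi$, we obtain both limits for $e_{-k}$. Fourier inversion and uniform approximation extend them to $\phi\in C_0(\R)+\C$. For a general $\phi$ there are $\phi',\phi''\in C_0(\R)+\C$ with $|\phi-\phi'|\le\phi''$ and with $\|\phi''(L)\Phi\|$ arbitrarily small. Applying \eqref{vel} to $\phi'$ and $\phi''$ completes the proof.
\end{proof}

\subsection{Conservation laws}
\begin{proof}[Proof of proposition \ref{pHier}]
\emph{Step 1: a characterization of the lifts.} For $B=(\lambda\phi)'(L)$ let $\cJ=\int_0^\infty S_\eta BS_\eta^*\dd\eta$. We have
\begin{equation*}
[S_\kappa^*,\cJ]=\int_0^\kappa S^*_{\kappa-\eta}BS_\eta^*\dd\eta,\qquad\|\cJ\Phi\|_{L^2(0,\kappa)}\le\kappa\|B\|\|\Phi\| .
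\end{equation*}
So $\cJ$ is regular, $[G,\cJ]=iB$ and $I_+\cJ=0$. Hence $\tilde\sigma(\phi)$ is regular, it satisfies the third identity in \eqref{hier}, and $I_+\tilde\sigma(\phi)=\sigma(\phi)I_+$. These properties determine it, because
\begin{equation}\label{uniq}
Z\text{ regular},\quad[G,Z]=0,\quad I_+Z=0\qquad\Longrightarrow\qquad Z=0 .
\end{equation}
Indeed, such a $Z$ commutes with the semigroup, so $(Z\Phi)(\xi)=I_+ZS_\xi^*\Phi=0$ for $\Phi\in\Dom(G)$.\\

\noindent\emph{Step 2: the commutators of $\cN_\kappa$.} From \eqref{VV} we get
\begin{equation*}
VN_\kappa=(N_\kappa+\hbar DS_\kappa^*)V,\qquad N_\kappa V^*=V^*(N_\kappa+\hbar S_\kappa^*D).
\end{equation*}
The first identity gives $\cN_\kappa V=V\cN_\kappa$. We also have $\cN_\kappa\Delta=\Delta\cN_\kappa$, by \eqref{DeltaS}. Since $S_\kappa^*D=(D+\kappa)S_\kappa^*$, the second identity yields
\begin{equation*}
[\cN_\kappa,T^*]=\hbar\kappa\,V^*S^*_{\kappa,2}\Delta=\hbar\kappa\,S_\kappa^*T^* .
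\end{equation*}
Next, a change of variables gives
\begin{equation*}
\big((\cN_\kappa\Delta^*-\Delta^*\cN_\kappa)F\big)(\xi)=\hbar\int_0^{\xi+\kappa}\big(\xi-(\xi-\eta)_+-(\eta-\kappa)_+\big)F(\xi+\kappa-\eta,\eta)\dd\eta .
\end{equation*}
The weight lies in $[0,\kappa]$. It equals $\kappa$ for $\kappa\le\eta\le\xi$, hence outside a set of $\eta$ of measure at most $2\kappa$. By the Cauchy--Schwarz inequality, this operator is $\hbar\kappa S_\k^*\Delta^*+O(\kappa^{3/2})$, where $S_\k^*$ stands for $S_\kappa^*$. Together with $[\cN_\kappa,D]=\hbar\kappa DS_\kappa^*$, this proves the first of the following formulas on $\cK$, and the other two are immediate:
\begin{equation}\label{NL}
[\cN_\kappa,L]=\hbar\kappa\,S_\kappa^*L+O(\kappa^{3/2}),\qquad[G,\cN_\kappa]=i\hbar S_\kappa^*,\qquad I_+\cN_\kappa=N_\kappa I_+ .
\end{equation}

\noindent\emph{Step 3: the long-time limit.} Let $\kappa=k/2t$ and $Y_t=U_t^*\cN_\kappa U_t$, so that $\|Y_t\|\le2R$. The first limit in \eqref{Nlim} follows from $e^{-itH}N_\kappa e^{itH}=V^*U_t^*S_\kappa^*U_tV$ and proposition \ref{pVel}. By corollary \ref{cExpl} and \eqref{NL},
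\begin{equation*}
[G,Y_t]=U_t^*[G+2tL,\cN_\kappa]U_t=\hbar\,U_t^*S_\kappa^*U_t\,(i-kL)+O(k\sqrt\kappa).
\end{equation*}
This converges strongly to $\hbar(i-kL)e^{ikL}=i\hbar(\lambda e_k)'(L)$.\\

\noindent Let $Y$ be the weak limit of $Y_t$ along some sequence. For $\Phi\in\Dom(G)$ the vectors $Y_t\Phi$ are bounded in $\Dom(G)$, so they converge weakly in $\Dom(G)$ along this sequence. Thus $Y$ is regular, $[G,Y]=i\hbar(\lambda e_k)'(L)$ and $I_+Y=\sigma(e_k)I_+$. By \eqref{uniq}, $Y=\tilde\sigma(e_k)$. This proves \eqref{Nlim}.\\

\noindent Since $[Y_t,L]=O(\kappa)$ and $Y_tV=Ve^{-itH}N_\kappa e^{itH}$, the first two identities in \eqref{hier} hold for $\phi=e_k$, $k\geq0$. Both are entire in $k$, so they hold for all $k$ and, after differentiation, for polynomials. Then
\begin{equation*}
E_nE_l=V^*\tilde E_nL^lV=V^*L^l\tilde E_nV=E_lE_n .
\end{equation*}
Finally, $Z=[\tilde E_n,\tilde E_l]$ commutes with $G$ by \eqref{hier} and the Jacobi identity, and $I_+Z=[E_n,E_l]I_+=0$. So $Z=0$.
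\end{proof}

\section{The action variables}\label{sSpec}
Let $J$ be a compact interval containing the spectrum of $L$ on $\cK$. By proposition \ref{pHier}, the positive map $\phi\mapsto\sigma(\phi)$ sends $C(J)$ into a commutative $C^*$-algebra of operators on $\cF_R$. Each character of this algebra defines a positive measure on $J$ of mass at most $R$. The spectral theorem thus provides a projection-valued measure $\sP$ on the space of such measures. We denote the generic measure by $\sigma$ too, so that the operator $\sigma(\phi)$ is the integral of $\int\phi\dd\sigma$ against $\sP$. This extends to Borel functions $\phi$ by bounded convergence. Since $\sigma(1)=M$, the constructions for different $R$ are compatible.

\begin{prop}\label{pWu}
The identity \eqref{Wu} holds for $\sP$-almost every $\sigma$.
\end{prop}

\noindent The roots of $y^2+\lambda y=\hbar\lambda^2$ are $-q_\pm\lambda$. For $\lambda\ne0$ the only nonnegative root is $m(\lambda)>0$. For $\lambda=0$ the equation excludes an atom. Hence $\sigma=\sum_{\lambda\in\Lambda}m(\lambda)\delta_\lambda$ for a unique $\Lambda\in\X$. This is theorem \ref{thm1} $(\mathrm a)$.

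\begin{prop}\label{pCharge}
If $xu_0\in L^2$, then $\sum_{\lambda\in\Lambda}q(\lambda)=Q$ for $\sP$-almost every finite $\Lambda$.
\end{prop}

\begin{prop}\label{pSimple}
If $xu_0\in L^2$, then $\sP$ has multiplicity one on the set of infinite $\Lambda$.
\end{prop}

\noindent These two propositions form part $(\mathrm b)$, and part $(\mathrm c)$ follows. Indeed, if $Q\notin q_+\N+q_-\N$, then almost every $\Lambda$ is infinite. If $Q=0$ and $q_+/q_-$ is irrational, then almost every $\Lambda$ is infinite or empty. The range of $\sP(\{\emptyset\})$ is $\ker V$. It has dimension at most one, because a joint eigenvector of the operators $a(\xi)$ is determined by its eigenvalue and its vacuum component.

\subsection{The quantized Wu identity}
We use the following form of the virial theorem.

\begin{lem}\label{lVir}
Let $B$ and $W_k$, $k\geq1$, be regular, with $\|W_k\|\to0$ as $k\to\infty$. Suppose that the operators $[G,W_k]B$ extend to uniformly bounded operators $C_k$ on $\cK$. Then $C_k\to0$ weakly.
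\end{lem}
\begin{proof}
For $\Phi\in\Dom(G)$ and $\Phi'\in\Dom(G^*)$ we have
\begin{equation*}
\langle C_k\Phi,\Phi'\rangle=\langle W_kB\Phi,G^*\Phi'\rangle-\langle W_kGB\Phi,\Phi'\rangle\to0 .
\end{equation*}
Both domains are dense in $\cK$.
\end{proof}

\begin{proof}[Proof of proposition \ref{pWu}]
Take $B=L$ and $W_k=k^{-1}e^{-ikL}\tilde\sigma(e_k)$. By \eqref{Nlim} we have $\|\tilde\sigma(e_k)\|\le2R$, so $\|W_k\|\to0$. Duhamel's formula on $\Dom(G)$ and the second identity in \eqref{GL} give
\begin{equation*}
[G,e^{-ikL}]L=\int_0^ke^{-i(k-s)L}(L+VV^*)e^{-isL}\dd s .
\end{equation*}
With \eqref{hier}, we find that $[G,W_k]L$ is the uniformly bounded operator
\begin{equation*}
C_k=\Big(Le^{-ikL}+\frac1k\int_0^ke^{-i(k-s)L}VV^*e^{-isL}\dd s\Big)\tilde\sigma(e_k)-\hbar L^2+\frac{i\hbar}kL .
\end{equation*}
Let $\psi\in C(J)$. By lemma \ref{lVir}, $V^*\psi(L)C_kV\to0$ weakly. Since $\tilde\sigma(e_k)V=V\sigma(e_k)$, this operator is, up to $O(1/k)$, the integral against $\sP$ of
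\begin{multline*}
\iint\psi(\lambda)\,\lambda\,e^{ik(\nu-\lambda)}\dd\sigma(\lambda)\dd\sigma(\nu)-\hbar\int\psi(\lambda)\lambda^2\dd\sigma(\lambda)\\
+\iiint\psi(\lambda)\,e^{ik(\nu-\lambda)}\Big(\frac1k\int_0^ke^{is(\lambda-\mu)}\dd s\Big)\mathrm d\sigma(\lambda)\dd\sigma(\mu)\dd\sigma(\nu).
\end{multline*}
We average over $k\in[1,K]$ and let $K\to\infty$. By dominated convergence, only $\nu=\lambda$ contributes to the double integral, and only $\mu=\nu=\lambda$ contributes to the triple integral. Hence the function
\begin{equation*}
\sigma\longmapsto\int\psi(\lambda)\big(\sigma\{\lambda\}^2+\lambda\,\sigma\{\lambda\}-\hbar\lambda^2\big)\dd\sigma(\lambda)
\end{equation*}
represents the zero operator, so it vanishes $\sP$-almost everywhere. It remains to let $\psi$ range over a countable dense subset of $C(J)$.
\end{proof}

\subsection{The total charge}
\begin{proof}[Proof of proposition \ref{pCharge}]
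Let $\delta>0$, and let $\Psi\in\cF_R$ lie in the range of $\sP(\{\Lambda\cap(-\delta,\delta)=\emptyset\})$. By \eqref{spec} we have $\one_{(-\delta,\delta)}(L)V\Psi=0$. So $V\Psi=L\Phi$, where $\Phi=\phi(L)V\Psi$ and $\phi(\lambda)=\lambda^{-1}\one_{|\lambda|\ge\delta}$. Now \eqref{bdry} gives
\begin{equation*}
\lim_{\kappa\to0^+}\frac1\kappa\int_0^\kappa b(\xi)\Psi\dd\xi=-\sigma(\phi)\Psi=\int_\X\sum_{\lambda\in\Lambda}q(\lambda)\,\sP(\mathrm d\Lambda)\Psi .
\end{equation*}
The mean on the left equals $\big(\frac1\kappa\int_0^\kappa v\big)\Psi+a(g_\kappa)\Psi$, with $g_\kappa=\kappa^{-1}\sqrt{\hbar\xi}\,\one_{(0,\kappa)}$. The function $v$ is continuous, and $v(0)=Q$. The functions $g_\kappa$ are bounded in $L^2$ and tend weakly to $0$. Hence $a^*(g_\kappa)\Psi'\to0$ weakly for every finite-particle vector $\Psi'$. Pairing with such vectors shows that the limit is $Q\Psi$. Since $\delta$ and $R$ are arbitrary, the proposition follows.
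\end{proof}

\subsection{Simplicity of the joint spectrum}
We regard the operators $E_n$ as functions on $\X$, and we write $F(E)$ for a polynomial in finitely many of them.

\begin{lem}\label{lPoly}
If $F$ is a nonzero polynomial, then $F(E)\ne0$ for $\sP$-almost every infinite $\Lambda$.
\end{lem}
\begin{proof}
We may assume that $F$ is real. By proposition \ref{pHier}, $\tilde F=F(\tilde E)$ is regular and self-adjoint, and
\begin{equation*}
[G,\tilde F]=iC,\qquad C=\hbar\sum_n(n+1)L^n\,(\partial_nF)(\tilde E).
\end{equation*}
Since $C$ commutes with $\tilde F$, we have $[G,k^{-1}e^{ik\tilde F}]=-Ce^{ik\tilde F}$. By lemma \ref{lVir}, $C$ vanishes on $\ker\tilde F$.\\

\noindent If $F(E)\Psi=0$, then $V\Psi\in\ker\tilde F$, and so
\begin{equation*}
0=\|CV\Psi\|^2=\hbar^2\,\E_\Psi\sum_{\lambda\in\Lambda}m(\lambda)\Big|\sum_n(n+1)\lambda^n\,(\partial_nF)(E)\Big|^2 .
\end{equation*}
A polynomial in $\lambda$ with infinitely many roots is zero. Thus every $(\partial_nF)(E)$ vanishes at almost every infinite $\Lambda$ at which $F(E)$ vanishes. Induction on the degree of $F$ completes the proof.
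\end{proof}

\begin{proof}[Proof of proposition \ref{pSimple}]
Here we work on all of $\cF$. Since $v\in H^1(\R_+)$, the function $(v-Qe^{-\xi})/\sqrt\xi$ lies in $L^2$. After conjugation by a Weyl operator, we may assume that $v=Qe^{-\xi}$. For $n\geq1$ let
\begin{equation*}
y_n=\int_0^\infty\xi^{n-1}e^{-\xi}\,b(\xi)^*\dd\xi .
\end{equation*}
Let $\cP^r_d\subset\cK^r$ be the span of the vectors
\begin{equation*}
\xi_1^{\alpha_1}\cdots\xi_r^{\alpha_r}e^{-\xi_1-\dots-\xi_r}\,y_{n_1}\cdots y_{n_l}\Omega,\qquad\sum_a\alpha_a+\sum_jn_j=d .
\end{equation*}
We have $\dim\cP^0_d\le\mathsf p(d)$, the number of partitions of $d$. The functions $\xi^{n-1/2}e^{-\xi}$ are total in $L^2(\R_+)$, so the monomials $y_{n_1}\cdots y_{n_l}\Omega$ are total in $\cF$.\\

\noindent All these vectors lie in the domains of the closed operators $V$, $\Delta$, $V^*$, $\Delta^*$ and $D$. Since $b(\xi)\Omega=Qe^{-\xi}\Omega$ and $[b(\xi),y_n]=\hbar\xi^ne^{-\xi}$, the operators $V$ and $\Delta$ preserve the index $d$. The operators $V^*$, $\Delta^*$ and $D$ increase it by one. Hence
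\begin{equation*}
E_n\cP^0_d\subset\cP^0_{d+n+1}.
\end{equation*}
This action of $E_n$ agrees with the spectral one, because each factor intertwines the projections $\one_{[0,R]}(\cM)$.\\

\noindent Give $E_n$ the weight $n+1$. The polynomials $F$ of weight $d$ form a space of dimension $\mathsf p(d)$. Take monomials $\Psi\in\cP^0_j$ and $\Psi'\in\cP^0_{j'}$. Since $\mathsf p$ is nondecreasing and grows subexponentially, there is a $d$ with $\mathsf p(d-j)+\mathsf p(d-j')>\mathsf p(d)$. Counting dimensions, we find polynomials $F$ and $F'$, not both zero, such that
\begin{equation*}
F(E)\Psi=F'(E)\Psi' .
\end{equation*}
Now decompose $\cF$ as a direct integral over $\X$ with respect to $\sP$. By lemma \ref{lPoly}, the components $\Psi(\Lambda)$ and $\Psi'(\Lambda)$ are linearly dependent for almost every infinite $\Lambda$. The monomials form a countable total family, so their components are total in almost every fiber. The fibers over infinite $\Lambda$ are therefore one-dimensional almost everywhere.
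\end{proof}

\section{The soliton resolution}\label{sRes}
In the first two statements, $q$ is one of $q_\pm$ and $A=V-q\Delta$. We also fix $\Phi=\chi(L)V\Psi$, where $\chi$ is a bounded Borel function that vanishes outside the half-line $\{q(\lambda)=q\}$.

\begin{prop}\label{pSol}
If $\rho(t)=o(|t|)$, then $\|\one_{|x_1-x_2|\le\rho(t)}AU_t\Phi\|\to0$.
\end{prop}

\noindent For $g$ continuous on $[0,\infty)^r$ we define
\begin{equation*}
(\Sigma_gF)(\xi)=\int_{\xi_1+\dots+\xi_r=\xi}gF\dd\xi_2\cdots\mathrm d\xi_r,\qquad\text{so that}\qquad B_g(x)\Psi=\int_0^\infty e^{ix\xi}(\Sigma_gV^r\Psi)(\xi)\dd\xi .
\end{equation*}

\begin{cor}\label{cFuse}
We have $\Sigma_gV^{r-1}U_t\Phi-q^{r-1}\tilde g(D)U_t\Phi\to0$. In particular, for continuous $h$ and $h^\flat(\xi)=\int_0^\xi h$,
\begin{equation}\label{Th}
Th(D)U_t\Phi-q\,h^\flat(D)U_t\Phi\to0 .
\end{equation}
\end{cor}

\noindent For $\phi,h\in C_0(\R)$ we have $\|[\phi_t,h(D)]\|\to0$. So every sequence of times tending to infinity has a subsequence along which each family $V^r\Psi_t$ has a Wigner measure \cite{LP}. This is a finite positive measure $\nu^r$ on $\R^r\times\R^r$ such that
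\begin{equation*}
\Big\langle\prod_{a=1}^r(\phi_a)_t(x_a)\,h_a(D_a)\,V^r\Psi_t,V^r\Psi_t\Big\rangle\longrightarrow\int\prod_{a=1}^r\phi_a(\lambda_a)h_a(\xi_a)\dd\nu^r .
\end{equation*}
The frequencies lie in $[0,R/\hbar]$. By \eqref{vel} and symmetry, the mass of $V^r\Psi_t$ where some $-x_a/2t$ lies outside a neighborhood of $J$ tends to $0$. Hence $\nu^r$ has compact support, and all bounded continuous $\phi_a$ and $h_a$ are allowed. With $p$ and $\theta$ as in definition \ref{defS}, let $\beta_\lambda$ be the probability measure $\frac\theta p(1-\frac\xi p)^{\theta-1}\one_{(0,p)}(\xi)\dd\xi$.

\begin{prop}\label{pWig}
On the set where $\lambda_1,\dots,\lambda_r$ are distinct,
\begin{equation*}
\nu^r=\E_\Psi\bigotimes_{a=1}^r\sigma(\mathrm d\lambda_a)\,\beta_{\lambda_a}(\mathrm d\xi_a).
\end{equation*}
\end{prop}

\noindent In the proofs we often use that $V$ is bounded on $L^2(\R^r;\cF_R)$, where it commutes with the functions of $x_a$ and of $D_a$ for $a\le r$.

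\subsection{The soliton equation}
\begin{proof}[Proof of proposition \ref{pSol}]
We first localize \eqref{square}. By \eqref{DeltaS},
\begin{equation*}
V^*S^*_{\kappa,2}V=N_\kappa,\qquad V^*S^*_{\kappa,2}\Delta=S_\kappa^*T^*,\qquad\Delta^*S^*_{\kappa,2}\Delta=DS_\kappa^* .
\end{equation*}
The operators $\Delta^*S^*_{\kappa,2}$ and $S_\kappa^*\Delta^*$ differ by an integral over an interval of length $\kappa$. So $\Delta^*S^*_{\kappa,2}V=S_\kappa^*T+O(\sqrt\kappa)$. Using $q^2=\hbar+q$, we obtain
\begin{equation}\label{locsq}
A^*S^*_{\kappa,2}A=\cN_\kappa+qS_\kappa^*L+O(\sqrt\kappa).
\end{equation}

\noindent Let $F_t=AU_t\Phi$ and $\kappa=k/2t$. Since $F_t$ is supported in $\R_+^2$ and $S^*_{\kappa,1}A=AS_\kappa^*$,
\begin{equation*}
\langle e^{i\kappa(x_1-x_2)}F_t,F_t\rangle=\langle S^*_{\kappa,2}F_t,S^*_{\kappa,1}F_t\rangle=\langle A^*S^*_{\kappa,2}A\,U_t\Phi,S_\kappa^*U_t\Phi\rangle .
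\end{equation*}
By \eqref{locsq}, \eqref{Nlim} and proposition \ref{pVel}, this converges to
\begin{equation*}
\big\langle\big(e^{-ikL}\tilde\sigma(e_k)+qL\big)\Phi,\Phi\big\rangle=\E_\Psi\sum_{\lambda\in\Lambda}|\chi(\lambda)|^2m(\lambda)\Big(\sum_{\mu\in\Lambda}m(\mu)e^{ik(\mu-\lambda)}+q\lambda\Big).
\end{equation*}
Where $\chi\neq0$ we have $q\lambda=-m(\lambda)$, which cancels the term $\mu=\lambda$. Complex conjugation gives the same limit formula for the opposite sign of $k$.\\

\noindent By L\'evy's continuity theorem, the distribution of $(x_1-x_2)/2t$ in $F_t$ converges weakly to the finite measure
\begin{equation*}
\E_\Psi\sum_{\lambda\neq\mu}|\chi(\lambda)|^2m(\lambda)m(\mu)\,\delta_{\mu-\lambda}.
\end{equation*}
This measure has no atom at $0$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of corollary \ref{cFuse}]
The case $r=1$ is trivial. For $r\geq2$ we write
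\begin{equation*}
\Sigma_gV^{r-1}U_t\Phi=q\,\Sigma_gV^{r-2}\Delta U_t\Phi+\Sigma_gV^{r-2}AU_t\Phi .
\end{equation*}
The first term is $q\,\Sigma_{g_1}V^{r-2}U_t\Phi$, where $g_1(\xi,\xi_3,\dots)=\int_0^\xi g(\xi-\eta,\eta,\xi_3,\dots)\dd\eta$. Since $\tilde g_1=\tilde g$, it is handled by induction.\\

\noindent It remains to show that the second term tends to $0$. The norm of $\Sigma_g$ on $\cK^r_R$ is at most the supremum of the $L^2$ norms of $g$ on the simplices $\{\sum\xi_a=\xi\}$, $\xi\le R/\hbar$. In this seminorm $g$ is a limit of functions in $C_c^\infty((0,\infty)^r)$, so we may assume that $g$ is such a function. Integration by parts shows that $\Sigma_g\circ(x_1-x_2)=-i\Sigma_{(\partial_1-\partial_2)g}$ is bounded. Hence $\|\Sigma_g\one_{|x_1-x_2|>\rho}\|\le C/\rho$. We conclude by proposition \ref{pSol} with $\rho=|t|^{1/2}$. Formula \eqref{Th} is the case $g(\xi_1,\xi_2)=h(\xi_1)$.
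\end{proof}

\subsection{Velocities and profiles}
\begin{proof}[Proof of proposition \ref{pWig}]
Let $\phi_1,\dots,\phi_r\in C_c(\R)$ be real, with disjoint supports.\\

\noindent\emph{Step 1: the law of the velocities.} We prove by induction on $r$ that, for all $\Psi,\Psi'\in\cF_R$,
\begin{equation}\label{marg}
\Big\langle\prod_{a=1}^r(\phi_a)_t(x_a)V^r\Psi_t,V^r\Psi'_t\Big\rangle\longrightarrow\Big\langle\prod_{a=1}^r\sigma(\phi_a)\Psi,\Psi'\Big\rangle .
\end{equation}
The case $r=1$ follows from \eqref{vel}. In the inductive step we may take $\Psi'=\Psi$, by polarization. Put $\Theta=\prod_{a<r}\phi_a(\lambda_a)$ and $\Theta_t=\prod_{a<r}(\phi_a)_t(x_a)$. We have
\begin{align*}
\langle\Theta_te^{-i\kappa x_r}V^r\Psi_t,V^r\Psi_t\rangle&=\langle\Theta_tN_\kappa V^{r-1}\Psi_t,V^{r-1}\Psi_t\rangle,\\
N_\kappa V^{r-1}&=V^{r-1}N_\kappa-\hbar\sum_{a<r}(D_a)_+e^{-i\kappa x_a}V^{r-1},
\end{align*}
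where the second line restates $\cN_\kappa V^{r-1}=V^{r-1}N_\kappa$. By \eqref{Nlim} and the induction hypothesis,
\begin{equation*}
\int\Theta\,e_k(\lambda_r)\dd\nu^r=\Big\langle\sigma(e_k)\prod_{a<r}\sigma(\phi_a)\Psi,\Psi\Big\rangle-\hbar\sum_{a<r}\int\Theta\,\xi_a\,e_k(\lambda_a)\dd\nu^{r-1}.
\end{equation*}
Each term is the Fourier transform of a compactly supported measure. The identity therefore holds for all real $k$, and then with $\phi_r$ in place of $e_k$. The last sum then vanishes, because $\phi_a\phi_r=0$. The resulting limit does not depend on the subsequence, which proves \eqref{marg}.\\

\noindent\emph{Step 2: an equation for the frequencies.} By step 1, $\nu^r$ gives no mass to $\{\lambda_1=0\}$ off the diagonals. So let $\phi_1$ be supported in an open half-line $\{q(\lambda)=q\}$. Choose $\chi\in C_c$, supported in the same half-line and equal to $1$ on the support of $\phi_1$. Set
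\begin{equation*}
\Phi_t=U_t\chi(L)V\Psi,\qquad\Phi'_t=U_t\phi_1(L)V\Psi .
\end{equation*}
Take $h,h_2,\dots,h_r\in C_c(\R)$, and consider the uniformly bounded sesquilinear forms
\begin{equation*}
\omega_t(F,F')=\Big\langle\prod_{a\ge2}(\phi_a)_t(x_a)h_a(D_a)\,V^{r-1}F,V^{r-1}F'\Big\rangle,\qquad F,F'\in L^2(\R;\cF_R).
\end{equation*}

\noindent By \eqref{VT}, the difference $V^{r-1}T^*\Phi'_t-T_1^*V^{r-1}\Phi'_t$ is the sum over $a\geq2$ of the terms
\begin{equation*}
\hbar\,\xi_a\prod_{a'\neq1,a}b(\xi_{a'})\,(\Delta\Phi'_t)(\xi_1,\xi_a).
\end{equation*}
Since $\phi_a\phi_1=0$, the second limit in \eqref{vel} shows that this term, multiplied by $(\phi_a)_t(x_a)$, tends to $0$. Moreover $T_1$ commutes with $V$ and with the scalar operators in the variables $a\geq2$. Hence
\begin{equation*}
\omega_t(h(D)\Phi_t,T^*\Phi'_t)=\omega_t(Th(D)\Phi_t,\Phi'_t)+o(1).
\end{equation*}
We apply \eqref{Th} to $Th(D)\Phi_t$ and to $T\Phi'_t$, and obtain
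\begin{equation*}
\omega_t(h(D)\Phi_t,L\Phi'_t)=\omega_t\big(\big((1-q)Dh(D)-qh^\flat(D)\big)\Phi_t,\Phi'_t\big)+o(1).
\end{equation*}
By \eqref{vel}, the vectors $\Phi_t$, $\Phi'_t$ and $L\Phi'_t$ agree up to $o(1)$ with $\chi_tV\Psi_t$, $(\phi_1)_tV\Psi_t$ and $(\lambda\phi_1)_tV\Psi_t$. Passing to the limit and multiplying by $-q/\hbar$, we get
\begin{equation*}
\int\big((p-\xi_1)h(\xi_1)-\theta h^\flat(\xi_1)\big)\,\phi_1(\lambda_1)\prod_{a\geq2}\phi_a(\lambda_a)h_a(\xi_a)\dd\nu^r=0,
\end{equation*}
where $p$ and $\theta$ are evaluated at $\lambda_1$.\\

\noindent\emph{Step 3: its solution.} Let $\pi$ be the conditional law of $\xi_1$ under $\nu^r$, given all the other variables. By step 2, almost everywhere off the diagonals,
\begin{equation*}
(p-\xi)\,\pi(\mathrm d\xi)=\theta\,\pi((\xi,\infty))\dd\xi\qquad\text{on }[0,\infty).
\end{equation*}
Thus $\pi$ is absolutely continuous on $[0,p)$. There the function $w(\xi)=\pi((\xi,\infty))$ solves $(p-\xi)w'=-\theta w$ with $w(0)=1$, so $w=(1-\xi/p)^\theta$. This accounts for all the mass, and $\pi=\beta_{\lambda_1}$. By symmetry the same holds for each $\xi_a$. These conditional laws do not depend on the other frequencies, so the $\xi_a$ are independent given $\lambda_1,\dots,\lambda_r$. Together with \eqref{marg}, this proves the proposition.
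\end{proof}

\subsection{End of the proof of theorem \ref{thm2}}
\begin{proof}
We have $\|V^s\Psi\|\le\|M^{s/2}\Psi\|$ and $\|\Delta V\Psi\|\le\hbar^{-1/2}\|M\Psi\|$. The right sides are conserved by the flow. Also $|\sS_\lambda(g,g')|\le Cm(\lambda)$. Replacing $\Psi$ by $\one_{[0,R]}(M)\Psi$ and letting $R\to\infty$, we may therefore assume that $\Psi\in\cF_R$.\\

\noindent Let $\chi^\pm$ be the indicator function of $\{q(\lambda)=q_\pm\}$, and let $\Phi^\pm=\chi^\pm(L)V\Psi$. By \eqref{spec}, the spectral measure of $L$ at $V\Psi$ has no atom at $0$. So $V\Psi=\Phi^++\Phi^-$, and \eqref{vel} applies to $\chi^\pm$.\\

\noindent$(\mathrm a)$. If $\Phi\in\cK$ corresponds to $f(x)=\int e^{ix\xi}\Phi(\xi)\dd\xi$, then $\Delta\Phi$ corresponds to $-i\frac{f(x)-f(y)}{x-y}$. Hence the vector in \eqref{riccati} corresponds to
\begin{equation*}
\sum_\pm\chi^\pm_t(x_1)(V-q_\pm\Delta)U_tV\Psi=\sum_\pm(V-q_\pm\Delta)U_t\Phi^\pm+o(1).
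\end{equation*}
We conclude by proposition \ref{pSol} and Plancherel's theorem.\\

\noindent$(\mathrm b)$. Corollary \ref{cFuse}, applied to $\Phi^+$ and $\Phi^-$, gives
\begin{equation*}
\Sigma_gV^r\Psi_t=\tilde g(D)\,q\big(-\tfrac x{2t}\big)^{r-1}V\Psi_t+o(1)\qquad\text{in }L^2(\R;\cF_R).
\end{equation*}
The maps $\Sigma_{g_a}V^{r_a}$ are bounded on $\cF_R$ and consist of commuting annihilation operators. We can therefore make this replacement in each factor of \eqref{resolution} in turn. By \eqref{vel}, replacing $q(\cdot)$ by a continuous function that differs from it only near $0$ causes an arbitrarily small error as $t\to\infty$. So, along any subsequence that defines $\nu^n$, the left side of \eqref{resolution} tends to
\begin{equation*}
\int\prod_{a=1}^n\phi_a(\lambda_a)\,q(\lambda_a)^{r_a+r'_a-2}\,\tilde g_a(\xi_a)\overline{\tilde g'_a(\xi_a)}\dd\nu^n .
\end{equation*}
By proposition \ref{pWig} and the identity $m(\lambda)\theta/p=q(\lambda)^2$, this is the right side of \eqref{resolution}. It does not depend on the subsequence.
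\end{proof}

\section{The multi-soliton manifolds}\label{sUN}
We prove proposition \ref{pUN}. Let $u_0\in q\,\mathcal U_N$. For $z\in\C^N$ with $\mathrm{Im}\,z_j<0$, put $f_j(\xi)=e^{-i\xi z_j}$ and $v_z=q\sum_jf_j$. Then $v$ is one of the functions $v_z$. The difference $v_z-v$ vanishes at $0$, so the coherent vector
\begin{equation*}
\Omega_z=\exp\Big(\int_0^\infty\frac{v_z(\xi)-v(\xi)}{\sqrt{\hbar\xi}}\,a(\xi)^*\dd\xi\Big)\Omega
\end{equation*}
belongs to $\cF$. It is holomorphic in $z$ and satisfies $b(\xi)\Omega_z=v_z(\xi)\Omega_z$. Let $\cG$ be the closed span of these vectors. It contains $\Omega$. The next lemma is the quantum counterpart of the invariance of $\mathcal U_N$ under the classical flow.

\begin{lem}\label{lInv}
The space $\cG$ is invariant under $\one_{[0,R]}(M)$ and under $e^{itH}$.
\end{lem}

\begin{proof}
By \eqref{intertw}, $e^{isM}\Omega_z$ is a joint eigenvector of the operators $b(\xi)$, with eigenvalue $e^{is\hbar\xi}v_z(\xi)$. So it is a multiple of $\Omega_{z'}$, where $z'_j=z_j-s\hbar$. Hence $\cG$ reduces $M$. Since $H$ is bounded on $\cF_R$, it remains to show that $V^*LV\Omega_z\in\cG$. We may assume that the $z_j$ are distinct, because these vectors are total in $\cG$.\\

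\noindent Write $b^*(f)=\int f(\xi)b(\xi)^*\dd\xi$ and $\gamma_j=\int f_j\bar v$. Differentiation gives
\begin{align*}
i\hbar\,\partial_{z_j}\Omega_z&=q\big(b^*(f_j)-\gamma_j\big)\Omega_z,\\
i\hbar\,\partial_{z_j}\big(b^*(f_j)\Omega_z\big)&=\big(\hbar\,b^*(\xi f_j)+q\,b^*(f_j)^2-q\gamma_jb^*(f_j)\big)\Omega_z .
\end{align*}
So $\cG$ contains $b^*(f_j)\Omega_z$ and $\big(\hbar\,b^*(\xi f_j)+q\,b^*(f_j)^2\big)\Omega_z$. On the other hand,
\begin{equation*}
V^*LV\Omega_z=b^*(\xi v_z-v_z*v_z)\Omega_z-q\sum_jb^*(f_j)^2\Omega_z .
\end{equation*}
We have $f_j*f_j=\xi f_j$, and $f_j*f_l$ is a linear combination of $f_j$ and $f_l$ for $j\neq l$. By \eqref{qeq}, $\xi v_z-v_z*v_z$ equals $-\hbar\sum_j\xi f_j$ modulo the span of the $f_j$. Thus $V^*LV\Omega_z\in\cG$.
\end{proof}

\begin{proof}[Proof of proposition \ref{pUN}]
Let $r=N+1$. For $B\subset\{1,\dots,r\}$ put $\xi_B=\sum_{a\in B}\xi_a$. M\"obius inversion over the partitions $\pi$ of $\{1,\dots,r\}$ gives
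\begin{equation*}
\sum_\pi\prod_{B\in\pi}(-q)^{|B|-1}(|B|-1)!\;v_z(\xi_B)=q^r\sum_{j_1,\dots,j_r\text{ distinct}}\ \prod_{a=1}^rf_{j_a}(\xi_a)=0 .
\end{equation*}
Replacing $v_z$ by $b$ on the left defines an operator that annihilates each $\Omega_z$ and intertwines the projections $\one_{[0,R]}(\cM)$. It is bounded on $\cF_R$, so it annihilates $\cG\cap\cF_R$.\\

\noindent Take $\Psi=\one_{[0,R]}(M)\Omega$. By lemma \ref{lInv}, $\Psi_t\in\cG\cap\cF_R$. Therefore $V^r\Psi_t$, which is the term of the finest partition, is a linear combination of the other terms. Each of these has the form $\Delta F_t$ in some pair of variables $(\xi_a,\xi_{a'})$, with $F_t$ bounded. By \eqref{DeltaS}, $(e^{-i\kappa x_a}-e^{-i\kappa x_{a'}})\Delta F_t\to0$. Fourier inversion then gives $(\phi_t(x_a)-\phi_t(x_{a'}))\Delta F_t\to0$ for $\phi\in C_c(\R)$.\\

\noindent It follows that $\prod_a(\phi_a)_t(x_a)V^r\Psi_t\to0$ whenever $\phi_1,\dots,\phi_r\in C_c(\R)$ have disjoint supports. By \eqref{marg}, $\Lambda$ has at most $N$ elements almost surely. Since $xu_0\in L^2$ and $Q=Nq$, proposition \ref{pCharge} gives $\sum_{\lambda\in\Lambda}q(\lambda)=Nq$. The numbers $q_+$ and $q_-$ have opposite signs, so $\Lambda$ has exactly $N$ elements and all of them satisfy $q(\lambda)=q$.
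\end{proof}

\end{document}
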